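\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\M}{\mathbb{M}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Dk}{\mathbb{D}}
\newcommand{\Cv}{\mathcal{C}}
\newcommand{\Fr}{\mathcal{F}}
\newcommand{\Lp}{\mathcal{L}}
\newcommand{\p}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
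\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Uniform Concentration]{Uniform Concentration of the Weil-Petersson Measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Weil-Petersson measure on the moduli space of closed surfaces of genus $g$ concentrates at a scale that does not depend on $g$. Although the diameter of moduli space has order $\sqrt g\log g$, the variance of every $1$-Lipschitz function is bounded by a universal constant, and this order is optimal. We deduce this from a Poincar\'e inequality whose constant is independent of the genus and whose remainder is an arbitrarily prescribed power of $1/g$. It follows that moduli spaces expand uniformly on all sets of at least polynomial measure. The source of the inequality is the curvature seen on very thick surfaces: a sequence of functions violating it would give a holomorphic isometric immersion of a piece of the universal Teichm\"uller space into a Hilbert space, and there is no such immersion.
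\end{abstract}

\maketitle

\section{Introduction}
Let $S_g$ be a closed oriented surface of genus $g\geq2$, with Teichm\"uller space $\Teich(S_g)$ and moduli space $\M_g$. The Weil-Petersson metric makes $\M_g$ a negatively curved K\"ahler orbifold of finite volume. We write $\Pb$ for its volume, normalized to be a probability measure.

Two aspects of this geometry have been studied as $g$ grows. One is the curvature. Following Huang \cite{Hu} and Teo \cite{Teo}, Wolf and Wu \cite{WW} gave bounds independent of $g$ and showed that the metric does not become flat, even at very thick surfaces. Bridgeman and Wu \cite{BW} obtained uniform bounds in the thin part. The other aspect is the shape of a $\Pb$-random surface, whose study goes back to Guth, Parlier and Young \cite{GPY} and Mirzakhani \cite{Mi13}. In this paper we ask how the measure is spread out with respect to the metric.

The diameter of $\M_g$ has order $\sqrt g\log g$: the upper bound is due to Cavendish and Parlier \cite{CP}, and the lower bound to Wu \cite{Wu}. So a $1$-Lipschitz function can vary by that much. Our first result says that on most of moduli space it varies by a bounded amount.

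\begin{theorem}\label{t:lip}
There is a constant $C$ such that, for every $g\geq2$ and every function $f$ on $\M_g$ that is $1$-Lipschitz for the Weil-Petersson distance,
\[\Var(f)\leq C.\]
\end{theorem}

The right side cannot be replaced by $o(1)$. The function $\min(1,\sqrt{\sys})$ is uniformly Lipschitz, and the systole has a non-degenerate limit law by Mirzakhani and Petri \cite{MP}. We know of no earlier bound in the literature for this variance that is independent of the genus.

\subsection{A uniform Poincar\'e inequality.}
Theorem~\ref{t:lip} follows from our main result.

\begin{theorem}\label{t:main}
For every $K>0$ there is a constant $C_K$ such that, for every $g\geq2$ and every bounded locally Lipschitz function $f$ on $\M_g$,
\[\Var(f)\leq C_K\Big(\int_{\M_g}|\nabla f|^2\,d\Pb+g^{-K}\|f\|_\infty^2\Big).\]
\end{theorem}

Inequalities that are independent of the dimension usually come from positive Ricci curvature or from a product structure. Here the Ricci curvature is negative and unbounded below. Our argument is closer to those of Matsushima \cite{Ma} and Garland \cite{Ga}, in which a local obstruction forces a global gap.

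\subsection{Uniform expansion.}
As in Gromov and Milman \cite{GM}, a Poincar\'e inequality controls neighborhoods of sets. Let $N_1(A)$ be the Weil-Petersson $1$-neighborhood of $A$.

\begin{corollary}\label{c:exp}
For every $K>0$ there is $c_K>0$ such that the following hold for large $g$.
\begin{enumerate}
\item If $g^{-K}\leq\Pb(A)\leq\frac12$, then $\Pb(N_1(A))\geq(1+c_K)\Pb(A)$.
\item Any two sets of measure at least $\delta\geq g^{-K}$ are within distance $c_K^{-1}\log(2/\delta)$ of each other.
\end{enumerate}
\end{corollary}

Thus if two properties each hold for one percent of the surfaces of genus $g$, then a deformation of bounded Weil-Petersson length carries a surface with the first property to a surface with the second. We record two more consequences.

\begin{corollary}\label{c:mix}
\begin{enumerate}
\item The distance between two independent random points of $\M_g$ has variance bounded independently of $g$.
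\item The Weil-Petersson heat semigroup $P_\tau$ satisfies, for bounded $f$,
\[\Var(P_\tau f)\leq e^{-\tau/C_K}\Var(f)+C_Kg^{-K}\|f\|_\infty^2.\]
\end{enumerate}
\end{corollary}

\subsection{A remark on the remainder.}
We do not remove the last term in Theorem~\ref{t:main}, so we do not prove a uniform lower bound for the first eigenvalue of $\M_g$. The theorem shows that if first eigenvalues tend to zero along some sequence of genera, then the sup norms of the normalized eigenfunctions grow faster than every power of $g$. Our argument is by contradiction and gives no numerical value for $C_K$.

\subsection{Discussion of the methods.}
The two parts of the paper use different methods. In the first we prove a rough inequality with a constant polynomial in $g$. We use an auxiliary Monge-Amp\`ere equation, an idea taken from the Green's function estimates of Guo, Phong, Song and Sturm \cite{GPSS} and Guedj and T\^o \cite{GT}, together with the diameter bound of Rafi and Tao \cite{RT}.

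The second part removes the dependence on $g$. Suppose that a function $u$ has Laplacian much smaller than its gradient. On a K\"ahler manifold this makes $u$ almost pluriharmonic. At each $X$, its differential is a quadratic differential on $X$, so we can ask where on the surface the energy of $u$ lies. Using the convexity of length functions, we show that almost none of it lies at points of bounded injectivity radius.

At the remaining points the surface looks like the disk. There we use the Poincar\'e series that produce the curved holomorphic lines of \cite{WW}, and show that deformations supported near such a point almost preserve Weil-Petersson volume. Averaging $u$ over these deformations gives, in the limit, a holomorphic isometric immersion of a four-dimensional piece of the universal Teichm\"uller space into a Hilbert space. We rule this out with Calabi's criterion \cite{Ca} and the K\"ahler potential of Takhtajan and Teo \cite{TT}. That computation is a geometric form of the non-unitarity of the Virasoro vacuum at small central charge \cite{FQS,Go}.

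\subsection{Plan of the paper.}
Section~\ref{s:pre} collects preliminaries. Part 1, which is Section~\ref{s:rough}, proves the rough inequality. Part 2 treats the energy in thin collars in Section~\ref{s:thin}, near short loops in Section~\ref{s:loops}, and at very thick points in Section~\ref{s:thick}. Section~\ref{s:end} proves the results stated above.

\section{Notations and Preliminaries}\label{s:pre}

\subsection{Background on the Weil-Petersson metric.}
Constants $C,c>0$ are universal unless a dependence is indicated. Put $n=3g-3$. A point $X\in\M_g$ has hyperbolic metric $\rho|dz|^2$, area element $dA$, Laplacian $\Delta$ and injectivity radius function $\inj$. Tangent vectors at $X$ are harmonic Beltrami differentials $\mu=\bar q/\rho$, with $\|\mu\|^2=\int_X|\mu|^2dA$. We write $\omega$ for the associated $(1,1)$-form, $\{\mu_i\}$ for an orthonormal basis, and $X_{\eps\mu}$ for the deformed surface.

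For a real function $u$ on $\M_g$, define the quadratic differential $q_u$ and the operator $\Box$ by
\[\p u(\mu)=\int_X\mu\,q_u\,dxdy,\qquad \Box u=\sum_i\p\pb u(\mu_i,\bar\mu_i).\]
Then $|\nabla u|^2=4|\p u|^2$, and the Riemannian Laplacian is $4\Box$. The norms $\|\cdot\|_2$ and $\|\cdot\|_\infty$ are taken on $(\M_g,\Pb)$. The universal curve $\Cv$ consists of the pairs $(X,p)$ with $p\in X$, and carries the measure $dm=dA\,d\Pb$. The \emph{energy density} of $u$ is the function $h=|q_u|^2/\rho^2$ on $\Cv$, so that $\int h\,dm=\|\p u\|_2^2$.

The operator $D=-2(\Delta-2)^{-1}$ has a positive kernel, fixes constants, and satisfies $D|\mu|^2\geq|\mu|^2/3$ \cite[Lemma 5.1]{Wf}. On the underlying surface of $X$, the hyperbolic metric of $X_{\eps\mu}$ is
\begin{equation}\label{e:metric}
\rho\,(1+|\eps|^2D|\mu|^2)\,|dz+\eps\mu\,d\bar z|^2+O(|\eps|^3).
\end{equation}
For real $\eps$, the path $X_{\eps\mu}$ has zero acceleration at $\eps=0$. See \cite{Ah,Wo86,Wf} for these facts.

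Put $q_i=\rho\bar\mu_i$ and $b=\sum_i|\mu_i|^2$.

\begin{lemma}\label{l:berg}
\begin{enumerate}
\item Both $b$ and $Db$ are at most $C(1+1/\inj)$.
\item Write $X=\Dk/\Gamma$ with $0$ lying over $p$. As $\inj(p)\to\infty$, uniformly in $X$ and $g$, the kernel $\sum q_i(z)\overline{q_i(\zeta)}$ tends locally uniformly to $\frac{12}\pi(1-z\bar\zeta)^{-4}$, and both $b$ and $Db$ tend to $\frac3{4\pi}$ in $C^2_{loc}(\Dk)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $b(p)$ is the maximum of $|\mu(p)|^2$ over unit vectors, the bound on $b$ follows from \cite[Proposition 1.1]{BW} and \cite[Proposition 3.1]{Teo}. At distance $x$ from a short geodesic of length $\ell$, within its collar,
\begin{equation}\label{e:inj}
\sinh(\inj)=\sinh(\ell/2)\cosh x,\qquad\Delta\log\sinh(\inj)=1.
\end{equation}
So $1/\sinh(\inj)$ is superharmonic there. Cutting it off smoothly between the values $2$ and $3$ gives a function $S$ on $X$ with $(2-\Delta)(S+C)\geq c(1+1/\inj)$. The maximum principle now bounds $Db$.

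The kernel in (2) is the Poincar\'e series of the kernel of the disk. On compact sets, its terms with $\gamma\neq1$ add up to $O(\sum_{\gamma\neq1}e^{-2d(0,\gamma0)})$. This tends to zero because the orbit is $2\inj(p)$-separated, which proves the claims about the kernel and $b$. On the ball of radius $\inj(p)/2$ about $p$, the function $f=Db-\frac3{4\pi}$ is bounded and $(2-\Delta)f\to0$ uniformly. The radial solution of $(2-\Delta)f_0=0$ grows exponentially, and comparison with it gives $f\to0$ locally uniformly. Elliptic regularity finishes the proof.
\end{proof}

\subsection{Length functions.}
For closed geodesics the following formula is due to Wolf \cite{Wf}; see also \cite{Wo08}. We need it for loops as well.

\begin{lemma}\label{l:var}
Let $c$ be a closed geodesic, or a geodesic loop at $p$, of length $d$. Let $\mu_c$ be the value of a harmonic $\mu$ in the unit tangent frame of $c$. With $p$ held fixed, the corresponding length on $X_{\eps\mu}$ is
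\[d+\re\int_c\eps\mu_c+\frac{|\eps|^2}2\int_cD|\mu|^2+\frac12\min_y\int_c\big((y'+\im\eps\mu_c)^2+y^2\big)+O(|\eps|^3).\]
Here $y$ is periodic in the first case and vanishes at the endpoints in the second.
\end{lemma}

\begin{proof}
Use Fermi coordinates $(s,y)$ along $c$, and let $M$ be the value of $\eps\mu$ in their frame. By \eqref{e:metric}, the graph of a function $y(s)$ of size $O(\eps)$ has, to second order, length element
\[1+\re M+\tfrac12|\eps|^2D|\mu|^2+\tfrac12y^2+\tfrac12(y'+\im M)^2+y\re M_y+y'\im M,\]
with $M$ evaluated on $c$. Harmonicity gives $M_y=-iM_s$ on $c$. So the last two terms add up to $(y\im M)'$, which integrates to zero. Now minimize over $y$.
\end{proof}

Since $\int y'=0$, the minimum is at least $(\int\im\eps\mu_c)^2/d$. Hence
\begin{equation}\label{e:levi}
\p d(\mu)=\frac12\int_c\mu_c,\qquad\p\pb d(\mu,\bar\mu)\geq\frac{|\p d(\mu)|^2}d+\frac12\int_cD|\mu|^2.
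\end{equation}
Let $\mathfrak m(c)$ be the largest length of the preimage of $c$ inside a unit ball of $\Dk$. The mean value inequality on unit balls of $\Dk$ gives $\int_c|\mu|^2\leq C\mathfrak m(c)\|\mu\|^2$. Therefore
\begin{equation}\label{e:grad}
|\p d|^2\leq C\,\mathfrak m(c)\,d,
\end{equation}
and the same holds for the total length of a multicurve. By the collar lemma, $\mathfrak m\leq C_L$ for simple multicurves of length at most $L$. For a simple closed geodesic of length $\ell$, Riera's formula \cite{Ri} and \eqref{e:levi} give
\begin{equation}\label{e:riera}
|\p\ell|^2\geq\frac{\ell}{2\pi},\qquad\Box\ell\geq\frac1{2\pi}.
\end{equation}

\subsection{Small subsurfaces.}
A \emph{subsurface} of $X$ will be compact and proper, with geodesic boundary, and possibly disconnected. Let $\ell_k(X)$ be the least boundary length of a subsurface of area $2\pi k$. By \eqref{e:grad}, $|\nabla\ell_k|\leq C_L$ wherever $\ell_k\leq L$. The next two lemmas are standard in the study of random surfaces; compare \cite{MT,NWX}.

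\begin{lemma}\label{l:vol}
We have $\Pb(\sys\leq\eps)\leq C\eps^2$ and $\Pb(\ell_k\leq L)\leq C_{k,L}\,g^{-k}$.
\end{lemma}

\begin{proof}
The first bound is \cite[Theorem 4.2]{Mi13}. For the second, apply Mirzakhani's integration formula \cite{Mi07} and the bound $V_{a,r}(\ell_1,\dots,\ell_r)\leq e^{\sum\ell_i/2}V_{a,r}$ for Weil-Petersson volumes. The subsurface has one of boundedly many topological types, and its complement has at most $3k$ boundary curves. For bounded $r$, \cite[Theorem 1.2]{MZ} gives $V_{a,r}\asymp(\chi-1)!\,(4\pi^2)^\chi/\sqrt\chi$ with $\chi=2a-2+r$. Summed over all ways of dividing $N=2g-2-k$ among the complementary components, the product of their volumes is therefore at most $C_k(N-1)!\,(4\pi^2)^N/\sqrt N\leq C_kg^{-k}V_{g,0}$.
\end{proof}

\begin{lemma}\label{l:fill}
Given $k\geq0$ and $L\geq1$, there are $k'$ and $L'$ with the following property for large $g$. Suppose $\ell_j(X)>L'$ for all $k<j\leq k'$.
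\begin{enumerate}
\item If $k\geq1$, there is at most one subsurface of area $2\pi k$ and boundary length at most $L$. The collar of width $L$ on the outside of its boundary is embedded.
\item If $k=0$, the loops of length at most $L$ at any given point lie in a cyclic group.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise $X$ contains two distinct such subsurfaces, or one together with an outer orthogeodesic of length at most $2L$, or two non-commuting loops at a point. A thin neighborhood of this configuration has boundary length at most $7L$ and area at most $4\pi k+1$. Fill in the complementary disks and annuli, and straighten the boundary. Hyperbolic disks and annuli have area at most their perimeter, so this adds area at most $CL$. The result is a subsurface with boundary length at most $7L$ and area $2\pi j$, where $k<j\leq2k+CL$.
\end{proof}

\subsection{Admissible functions.}
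We call a smooth real function $u$ on $\M_g$ \emph{admissible} if $u$ and $\Box u$ are bounded. The following cutoffs justify our integrations by parts near the boundary of moduli space.

\begin{lemma}\label{l:cut}
There are compactly supported Lipschitz functions $\chi_j\uparrow1$ such that $\int|\nabla\chi_j|^2(1+|\nabla u|^2)\,d\Pb\to0$ for every admissible $u$. Moreover $\|\p u\|_2<\infty$ and $\|\p\pb u\|_2\leq\|\Box u\|_2$.
\end{lemma}

\begin{proof}
For a compactly supported Lipschitz $\chi$, integration by parts gives
\begin{equation}\label{e:cacc}
\int\chi^2|\p u|^2\leq2\|u\|_\infty\int\chi^2|\Box u|+4\|u\|_\infty^2\int|\p\chi|^2.
\end{equation}
Where $\sys\leq1$ we have $|\nabla\log\sys|^2\leq C/\sys$. So by \eqref{e:cacc} and Lemma~\ref{l:vol}, the energy of $u$ on $\{2^{-i-1}\leq\sys\leq2^{-i}\}$ is at most $C_u2^{-i}$. Let $\chi_j$ increase from $0$ to $1$, linearly in $\log\sys$, between $\sys=2^{-2j}$ and $\sys=2^{-j}$. The integral in the statement is then $O_u(1/j)$.

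Finally, $(|\p\pb u|^2-|\Box u|^2)\omega^n$ is a constant multiple of the exact form $d(\pb u\wedge\p\pb u\wedge\omega^{n-2})$. Integrating against $\chi_j^2$ gives
\[\|\chi_j\p\pb u\|_2\leq\|\Box u\|_2+C_g\big\||\nabla\chi_j||\nabla u|\big\|_2,\]
and we let $j\to\infty$.
\end{proof}

\part{A polynomial bound}

\section{A rough Poincar\'e inequality}\label{s:rough}
The goal of this section is the following estimate.

\begin{proposition}\label{p:rough}
For every $K\geq1$ there is $N$ such that, for large $g$, every smooth $u$ on $\M_g$ with $|u|\leq1$ satisfies
\[\Var(u)\leq g^N\|\p u\|_2+g^{-K}.\]
\end{proposition}

We first show that a quasi-plurisubharmonic function is seldom far below its maximum. We use the Teichm\"uller metric, which is the Kobayashi metric, and its norm $\|\cdot\|_T$. By Lemma~\ref{l:berg},
\begin{equation}\label{e:teich}
c\min(1,\sqrt{\sys})\,\|\cdot\|_T\leq\|\cdot\|\leq C\sqrt g\,\|\cdot\|_T.
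\end{equation}
Rafi and Tao \cite{RT} proved that, for small $\eps$, the set $\{\sys\geq\eps\}\subset\M_g$ has Teichm\"uller diameter at most $C\log(g/\eps)$.

\begin{lemma}\label{l:tail}
For every $K\geq1$ there is $N$ such that the following holds for large $g$. Let $v\leq0$ be quasi-plurisubharmonic on $\M_g$ with $i\p\pb v\geq-2\omega$, and suppose that $v(X_0)=0$ at a point with $\sys(X_0)\geq g^{-K}$. Then $\Pb(v\leq-g^N)\leq g^{-K}$.
\end{lemma}

\begin{proof}
Put $\eps=g^{-K}$. Let $B(X)\subset\Teich(S_g)$ be the Teichm\"uller ball about $X$ of a small universal radius. Fix $X$ with $\sys(X)\geq\eps/C$, and choose lifts of $X_0$ and $X$ at distance $d\leq C\log(g/\eps)$.

On the Teichm\"uller disk through these two points, $i\p\pb v$ is at least $-Cg$ times the Poincar\'e form, by \eqref{e:teich}. So the mean of $v$ on the circle of radius $d$ about $X_0$ is at least $-Cgd$. A fraction $ce^{-2d}$ of this circle lies in $B(X)$, and $v\leq0$. Hence some $X'\in B(X)$ has $v(X')\geq-M$, where $M\geq Cg$ is bounded by a power of $g$ depending only on $K$.

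Now use the Bers embedding centered at $X$. Its image lies between two balls of universal radii for the Nehari norm \cite{IT}. After scaling that norm, the Teichm\"uller norm is therefore comparable to it on its unit ball $\mathbb B$. We may also assume that $c\mathbb B\subset B(X)$, and that $B(Y)\subset\frac18\mathbb B$ for all $Y\in B(X)$.

On each disk $z\mapsto X'+ze/2$, with $|z|<1$ and $e\in\p\mathbb B$, the function $(v+Cg(|z|^2-1))/2M$ is subharmonic, non-positive, and at least $-1$ at the origin. So $\int_{|z|<1/2}e^{-v/2M}\leq C$ by \cite[\S4.4]{Ho}. In polar coordinates about $X'$, this shows that the Lebesgue average of $e^{-v/2M}$ on $X'+\frac14\mathbb B$ is at most $Cn$.

Put $\Lambda=(Cg/\eps)^n$. By \eqref{e:teich}, the density of Weil-Petersson volume varies on $\mathbb B$ by a factor of at most $\Lambda$. After enlarging $C$, the Weil-Petersson average of $e^{-v/2M}$ on $B(X)$ is at most $\Lambda$, and $\vol B(Y)/\vol B(X)\in[\Lambda^{-1},\Lambda]$ for $Y\in B(X)$. Let $E=\{v\leq-t,\ \sys\geq\eps\}$, with preimage $\widetilde E\subset\Teich(S_g)$. Exchanging the order of integration gives
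\[\Pb(E)\leq\Lambda\int_{\M_g}\frac{\vol(\widetilde E\cap B(X))}{\vol B(X)}\,d\Pb(X)\leq\Lambda^2e^{-t/2M}.\]
Take for $t$ a large power of $g$, and add $\Pb(\sys<\eps)\leq C\eps^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:rough}]
Put $F=\frac14(u-\int u\,d\Pb)$, so that $|F|\leq\frac12$. We first find a quasi-plurisubharmonic $\varphi\leq0$ on $\M_g$ with
\begin{equation}\label{e:ma}
i\p\pb\varphi\geq-\omega,\qquad\Box\varphi\geq F-F^2.
\end{equation}
By Looijenga \cite{Lo}, $\M_g$ has a finite Galois orbifold cover $M'$ whose Deligne-Mumford compactification $\overline{M'}$ is a projective manifold. By Wolpert \cite{Wo85}, $\omega$ extends to $\overline{M'}$ as a positive current with continuous potentials, in a K\"ahler class. Choose smooth volume forms $\Omega_j$ on $\overline{M'}$, of total mass $[\omega]^n$, with $\Omega_j\geq(1-1/j)(1+F)\omega^n$ on compact sets exhausting $M'$. Yau's theorem \cite{Ya} gives K\"ahler forms $\omega+i\p\pb\varphi_j$ with top powers $\Omega_j$, where $\sup\varphi_j=0$. A subsequence of the $\varphi_j$ converges in $L^1$ to an $\omega$-plurisubharmonic function $\varphi\leq0$. The inequality of arithmetic and geometric means gives, in the limit,
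\[n+\Box\varphi\geq n(1+F)^{1/n}\geq n+\log(1+F)\geq n+F-F^2.\]
Averaging over the Galois group, we obtain \eqref{e:ma}.

Next we move the maximum away from the boundary. Let $\theta$ be smooth and non-increasing, with $\theta(\ell)=\log(1/\ell)$ for $\ell\leq\frac12$ and $\theta(\ell)=0$ for $\ell\geq1$. Put $s=\sum_\gamma\theta(\ell_\gamma)$, summed over simple closed geodesics. At most $n$ terms are non-zero. By \eqref{e:levi}, \eqref{e:grad}, \eqref{e:riera} and $D|\mu|^2\geq|\mu|^2/3$,
\[i\p\pb s\leq Cg\,\omega,\qquad\Box s\leq Cg-c/\sys.\]
Put $\delta=g^{-K-2}$. The function $\varphi-\delta s$ tends to $-\infty$ at the boundary, so it attains its maximum at some $X_0$. Let $v$ be this function minus its maximum. A strictly subharmonic function has no local maximum, so $\sys(X_0)\geq c\delta$. Also
\[i\p\pb v\geq-2\omega,\qquad\Box v\geq F-F^2-C\delta g\geq-1.\]
By Lemma~\ref{l:tail}, $\Pb(v\leq-M)\leq g^{-K-1}$ for some $M$ equal to a power of $g$ depending only on $K$.

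The function $v_M=\max(v+M,0)$ has compact support and satisfies
\[\Box v_M\geq\mathbf 1_{\{v>-M\}}(F-F^2-C\delta g)\geq-1.\]
Hence $\|\p v_M\|_2^2=-\int v_M\Box v_M\leq M$. Testing against $1+u\geq0$ gives
\[\sqrt M\,\|\p u\|_2\geq\int(1+u)\Box v_M\geq\tfrac14\Var(u)-\tfrac18\Var(u)-Cg^{-K-1}.\qedhere\]
\end{proof}

\part{Bounds independent of the genus}

This part proves the following estimate, from which Theorem~\ref{t:main} follows quickly.

\begin{theorem}\label{t:key}
For every $K$ there is $c_K>0$ such that, for large $g$, every admissible $u$ with $\|u\|_\infty\leq g^K\|\p u\|_2$ satisfies
\[\|\Box u\|_2\geq c_K\|\p u\|_2.\]
\end{theorem}

Suppose that this fails. Then, along a sequence of genera tending to infinity, there are admissible functions $u=u_g$ with
\begin{equation}\label{e:seq}
\|\p u\|_2=1,\qquad\|u\|_\infty\leq g^K,\qquad\|\p\pb u\|_2\leq\|\Box u\|_2\to0.
\end{equation}
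We fix such a sequence in Sections~\ref{s:thin}--\ref{s:thick}, and take all limits along it. Note that $h\,dm$ is a probability measure on $\Cv$.

\section{The energy in thin collars}\label{s:thin}

\begin{proposition}\label{p:thin}
For all small $\eta$ we have $\int_{\{\inj<\eta\}}h\,dm\leq C\sqrt\eta$.
\end{proposition}

The proof uses the fact that, for a short geodesic, the gradient of $\ell^2$ is almost holomorphic. Let $\gamma$ be a short geodesic with length $\ell$ and standard collar $C_\gamma$. Put
\[\|\mu\|_\gamma^2=\int_{C_\gamma}D|\mu|^2dA.\]
The collars are disjoint, so $\sum_\gamma\|\mu\|_\gamma^2\leq\|\mu\|^2$. Also $\int_{C_\gamma}|\mu|^2\leq3\|\mu\|_\gamma^2$.

On the annular cover of $\gamma$, split $\mu$ into its rotation invariant part and a remainder $\mu'$. In the frame of the curves at distance $x$ from $\gamma$, the invariant part equals $\alpha\sech^2x$, where $\alpha=\ell^{-1}\int_\gamma\mu_\gamma$. By \cite[Proposition 3.3]{BW}, in the thin part of the collar
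\begin{equation}\label{e:modes}
|\mu'|^2\leq C\inj^4\,\|\mu\|_\gamma^2.
\end{equation}
Note also that $|\nabla\ell|^2\asymp\ell$, by \eqref{e:grad} and \eqref{e:riera}.

\begin{lemma}\label{l:hess}
We have $\Hess(\ell^2/2)(\mu,\mu)=\frac32|\int_\gamma\mu_\gamma|^2+E(\mu)$, where $E$ is a real quadratic form with $0\leq E(\mu)\leq C\ell^3\|\mu\|_\gamma^2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:var},
\[\Hess\ell(\mu,\mu)=\int_\gamma D|\mu|^2+\min_y\int_\gamma\big((y'+\im\mu_\gamma)^2+y^2\big).\]
The minimum equals $\ell(\im\alpha)^2$ plus a term between $0$ and $\int_\gamma|\mu'|^2$, and that term is controlled by \eqref{e:modes}.

The first integral equals $\int|\mu|^2G_1\,dA$ over the annular cover, where $G_1\asymp e^{-2|x|}$ is the potential of $\gamma$ for the operator $D$. Since $D(\sech^4x)=\frac12\sech^2x$, the invariant part contributes $\frac12\ell|\alpha|^2$. By Fourier orthogonality, what remains is $\int|\mu'|^2G_1$. In the same way $\|\mu\|_\gamma^2\geq\int|\mu'|^2G_2$, where $G_2$ is the potential of $C_\gamma$. The half-width of the collar is $\log(1/\ell)+O(1)$. So $G_1\leq C\ell^2G_2$ outside the thin part of the collar, while inside it $G_1\leq C\ell^2/\inj^2$ and \eqref{e:modes} applies. Thus $\int|\mu'|^2G_1\leq C\ell^2\|\mu\|_\gamma^2$.

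We have shown that $\Hess\ell=\frac12\ell|\alpha|^2+\ell(\im\alpha)^2$, up to a non-negative form bounded by $C\ell^2\|\mu\|_\gamma^2$. Multiply by $\ell$ and add $(d\ell)^2=\ell^2(\re\alpha)^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:thin}]
We integrate over the space of pairs $(X,\gamma)$ with $\gamma$ short; that is, we sum over $\gamma$ and integrate against $\Pb$. Put $Z=\nabla(\ell^2/2)$ and $a=\p u(Z)$. Then $|Z|^2\asymp\ell^3$ and $|a|\asymp\ell^2|\alpha|$, where $\alpha$ is the coefficient belonging to $\mu=\nabla u$. So the energy of the invariant part of $\nabla u$ on $C_\gamma$ is comparable to $\ell^{-3}|a|^2$. By \eqref{e:modes}, it suffices to show that
\begin{equation}\label{e:thin}
\int_{\{\ell<\eta\}}\ell^{-3}|a|^2\leq C\sqrt\eta.
\end{equation}

The main term in Lemma~\ref{l:hess} is Hermitian, so only $E$ contributes to $\pb Z$. Hence
\[|\pb a|\leq|\p\pb u(Z,\cdot)|+C\ell^3\|\nabla u\|_\gamma.\]
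Every tangent vector $\mu$ satisfies $|\langle\mu,Z\rangle|^2\leq C\ell^3\|\mu\|_\gamma^2$, by the same comparison of $\alpha$ with the energy on the collar. Summing over $\gamma$ and using \eqref{e:seq}, we get
\begin{equation}\label{e:a}
\int\ell^{-3}\big(|a|^2+|\pb a|^2\big)\leq C.
\end{equation}
On a K\"ahler manifold, $\p f$ and $\pb f$ have the same $L^2$ norm for compactly supported $f$. Apply this to $f=\ell^{-1}a$, cut off at a fixed small value of $\ell$ and by the functions of Lemma~\ref{l:cut}. Since $|\nabla\ell^{-1}|^2\asymp\ell^{-3}$, we find
\begin{equation}\label{e:da}
\int\ell^{-2}|\nabla a|^2\leq C.
\end{equation}

By Lemma~\ref{l:berg}, the trace of $E$ is at most $C\ell^3\int_{C_\gamma}Db\leq C\ell^3\log(1/\ell)$. So $\dv Z=3|\nabla\ell|^2+O(\ell^2)$, and for small $\ell$
\[\dv(\ell^{-4}Z)=-\ell^{-4}\big(|\nabla\ell|^2+O(\ell^2)\big)\leq-c\ell^{-3}.\]
Let $\kappa(\ell)$ increase from $0$ to $1$ on $[\eps,2\eps]$, equal $1$ on $[2\eps,\eta]$, and decrease to $0$ on $[\eta,2\eta]$. Integrating the divergence of $\kappa\ell^{-4}|a|^2Z$ gives
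\begin{equation}\label{e:div}
c\int\kappa\,\ell^{-3}|a|^2\leq C\int_{\{\eps<\ell<2\eps\}}\ell^{-3}|a|^2+\int\kappa\,\ell^{-4}Z|a|^2.
\end{equation}
The first term on the right tends to zero with $\eps$. For the second, let $J$ be the complex structure. Then
\[Z|a|^2=2\im(\bar a\,(JZ)a)+O(\ell^{3/2}|a||\pb a|).\]
By \eqref{e:a}, the error term contributes at most $C\sqrt\eta$ to \eqref{e:div}. By Wolpert's duality \cite{Wo83}, $JZ$ is a constant multiple of $\ell$ times the twist field along $\gamma$. Its flow preserves $\ell$ and the volume, and has a fixed period. On each orbit, Wirtinger's inequality bounds the integral of $\im(\bar a\,(JZ)a)$ by $C\int|(JZ)a|^2$. So this term contributes at most $C\int\kappa\,\ell^{-1}|\nabla a|^2$, which is at most $C\eta$ by \eqref{e:da}. This proves \eqref{e:thin}.
\end{proof}

\section{The energy near short loops}\label{s:loops}
We now extend Proposition~\ref{p:thin} to all bounded values of the injectivity radius.

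\begin{proposition}\label{p:loops}
For every fixed $R$, we have $\int_{\{\inj\leq R\}}h\,dm\to0$.
\end{proposition}

\subsection{A weighted inequality on the universal curve.}
For $p$ fixed on the underlying surface, $\eps\mapsto(X_{\eps\mu},p)$ is a holomorphic curve in $\Cv$. Its tangent $\tilde\mu$ is the horizontal lift of $\mu$ for the form $\psi=i\p\pb\log\rho$. This closed form restricts to $dA$ on the fibers, and $\psi(\tilde\mu,\bar{\tilde\mu})=D|\mu|^2$ \cite{Wo86}. Put $\beta=1+Db$ and
\[\Lp f=\sum_i\p\pb f(\tilde\mu_i,\bar{\tilde\mu}_i)+\frac\beta2\,\Delta f.\]
Let $|\cdot|_*$ be the corresponding norm on covectors, so that $\Lp(f^2)=2f\Lp f+2|\p f|_*^2$. Up to a constant,
\[\Lp f\,dm=i\p\pb f\wedge(n\psi\wedge\omega^{n-1}+\omega^n).\]
The form in parentheses is closed. So $\Lp$ is symmetric for $m$, and the Bochner-Kodaira identity holds: for a compactly supported section $s$ of a holomorphic line bundle with metric $e^{-\Phi}$,
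\begin{equation}\label{e:bk}
\int|\nabla^{1,0}s|_*^2\,dm=\int|\pb s|_*^2\,dm+\int(\Lp\Phi)|s|^2\,dm.
\end{equation}

We regard $q_u$ as a section over $\Cv$ of the square of the relative canonical bundle. It is holomorphic along the fibers, and $\int|\pb q_u|_*^2\,dm=\|\p\pb u\|_2^2$. The hyperbolic metric on this bundle has $\Lp(2\log\rho)\leq4\beta$. This is unbounded in the thin part, so we correct it by a weight.

Where $\inj$ is small, let $r=\log\sinh(\inj)$. It is a convex increasing function of $\log d$, where $d=2\inj$ is the length of the shortest loop. So \eqref{e:levi} and \eqref{e:inj} give $\Lp r\geq\beta/2$. Let $w\leq1$ be a smooth increasing function of $r$ that equals $1$ for $r\geq-1$ and is a constant multiple of $e^{8r}$ for $r\leq-2$. By Lemma~\ref{l:berg}, $\beta$ is bounded where $r\geq-2$, and $|\p r|_*$ is bounded where $-2\leq r\leq-1$. Hence
\begin{equation}\label{e:w}
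\Lp(2\log\rho-\log w)\leq C_0\quad\text{on }\Cv.
\end{equation}
By Proposition~\ref{p:thin}, a sequence of sets has $h\,dm$-measure tending to zero if and only if it has $wh\,dm$-measure tending to zero. We call such sets \emph{negligible}.

\begin{lemma}\label{l:hardy}
Let $f>0$ be smooth on an open set $U\subset\Cv$, with
\begin{equation}\label{e:drift}
\Lp f\geq\kappa(1+f),\qquad|\p f|_*^2\leq C_1f.
\end{equation}
There is $C_2$, depending only on $\kappa$ and $C_1$, such that every locally Lipschitz $\chi$ with $0\leq\chi\leq1$ and support in $U$ satisfies
\[\int\chi^2wh\,dm\leq C_2\int|\p\chi|_*^2\,wh\,dm+C_2\|\p\pb u\|_2^2.\]
\end{lemma}

\begin{proof}
By Lemma~\ref{l:cut}, we may assume that $\chi$ has compact support. Put $L=4C_1/\kappa$, and let
\[\phi=-\frac{A}{f+L},\qquad\vartheta=\frac{\kappa f}{2C_1}.\]
By \eqref{e:drift},
\[\Lp\phi\geq\frac{A\kappa(1+f)}{2(f+L)^2},\qquad\Lp\vartheta-|\p\vartheta|_*^2\geq\frac{\kappa^2f}{4C_1}.\]
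Fix $A$ so large that the sum of the two right sides is at least $C_0+1$ for all $f>0$.

Let $s=\chi q_u$, with the metric $|s|^2=\chi^2whe^\phi$. Integration by parts gives
\[\int|s|^2\Lp\vartheta\leq\int|s|\,|\p\vartheta|_*\big(|\nabla^{1,0}s|_*+|\pb s|_*\big)\leq\int\big(|\p\vartheta|_*^2|s|^2+|\nabla^{1,0}s|_*^2+|\pb s|_*^2\big).\]
Combining this with \eqref{e:bk} and \eqref{e:w}, we get
\[\int|s|^2\leq\int\big(\Lp\phi+\Lp\vartheta-|\p\vartheta|_*^2-C_0\big)|s|^2\leq2\int|\pb s|_*^2.\]
Since $e^{-A/L}\leq e^\phi\leq1$, the lemma follows.
\end{proof}

\subsection{Removing subsurfaces and loops.}
The length functions we use will satisfy \eqref{e:drift} because of the following observation. Suppose that $z$ lies within a bounded distance of a point of sufficiently large injectivity radius. By Lemma~\ref{l:berg}, $b\geq\frac15$ on the unit ball about that point. The kernel of $D$ is positive, so
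\begin{equation}\label{e:Db}
Db(z)\geq c.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:loops}]
We first claim that $\{\ell_k\leq L\}$ is negligible for all fixed $k\geq1$ and $L$.

\emph{Step 1: large $k$.} Apply \eqref{e:cacc} to $\chi=\min(1,(L+1-\ell_k)_+)$. By \eqref{e:seq} and Lemma~\ref{l:vol}, the energy of $u$ on $\{\ell_k\leq L\}$ is at most $C_{k,L}(g^{K-k/2}+g^{2K-k})$. This proves the claim for $k>2K$.

\emph{Step 2: descending induction.} Assume the claim for all indices greater than $k$. Fix $R\geq1$. Let $k'$ and $L'$ be given by Lemma~\ref{l:fill} for $L=10R+W$, where $W$ is a large universal constant. Put
\[\ell_*=\min_{k<j\leq k'}\ell_j,\qquad\chi_*=\min\big(1,(\ell_*-L'-1)_+\big).\]
The gradient of $\chi_*$ is bounded by a constant depending on $L'$. By the inductive hypothesis, $\chi_*=1$ off a negligible set.

On $U=\{\ell_*>L',\ \ell_k<R+1\}$, the function $f=\ell_k$ is the boundary length of a unique subsurface, so it is smooth. The outer collars of that subsurface are embedded. Hence its boundary has $\mathfrak m\leq C$, and $|\p f|_*^2\leq Cf$ by \eqref{e:grad}. Along a boundary curve of length at least $1$, the middle of the outer collar of width $W$ has large injectivity radius, so \eqref{e:Db} holds on the curve. With \eqref{e:levi} and \eqref{e:riera}, this gives $\Lp f\geq c(1+f)$.

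So \eqref{e:drift} holds with universal constants. Apply Lemma~\ref{l:hardy} to
\[\chi=\chi_*\min\big(1,(2-2f/R)_+\big).\]
Off a negligible set $|\p\chi|_*^2\leq C/R$, and on that set $|\p\chi|_*$ is bounded independently of $g$. Therefore
\begin{equation}\label{e:step}
\limsup\int_{\{f\leq R/2,\ \chi_*=1\}}wh\,dm\leq C/R.
\end{equation}
Since $R$ is arbitrary, the claim follows for $k$.

\emph{Step 3: loops.} Define $\ell_*$ and $\chi_*$ as before, now with $k=0$. Let $U=\{\ell_*>L',\ 2\inj<R+1\}$. At a point $(X,p)\in U$, the ball of radius $L/2$ about $p$ is isometric to a ball in a hyperbolic cylinder. Let $c$ be the shortest loop at $p$, with length $d$, and let $\ell\leq d$ be the length of the simple closed geodesic in its class. Then $f=d+\ell$ is smooth on $U$, and we check \eqref{e:drift}.

By Lemma~\ref{l:fill}, the lifts of $c$ that meet a given unit ball lie on one convex curve, so $\mathfrak m(c)\leq C$. The closed geodesic also has $\mathfrak m\leq C$. For $\ell\leq1$ this follows from the collar lemma. For $\ell\geq1$ it follows from Lemma~\ref{l:fill}, because the geodesic then passes within $d/2+C$ of $p$. Along the fiber, the gradient of $d$ is at most $C\min(1,d)$, while $\beta\leq C(1+1/d)$. Thus $|\p f|_*^2\leq Cf$.

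The function $d$ is convex in $p$, so \eqref{e:levi} gives $\Lp d\geq\frac12\int_cDb$. The formulas for a Lambert quadrilateral show that $\sinh(\inj)\geq\tanh(d/2)$ along $c$. If $d\geq1$, moving a bounded distance away from the core of the cylinder therefore brings us to a point of large injectivity radius. So \eqref{e:Db} holds along $c$. Since also $\Lp\ell\geq1/2\pi$, we get $\Lp f\geq c(1+f)$.

Hence \eqref{e:step} holds for this $f$ as well. As $f\leq4\inj$ and $R$ is arbitrary, the proposition follows.
\end{proof}

\section{The energy at very thick points}\label{s:thick}
By Proposition~\ref{p:loops}, there are numbers $R_g\to\infty$ with
\begin{equation}\label{e:escape}
\int_{\{\inj\leq R_g^2\}}h\,dm\to0.
\end{equation}
In this section we derive a contradiction from \eqref{e:seq} and \eqref{e:escape}.

\subsection{A slice of the universal Teichm\"uller space.}
Let $\sigma$ be a smooth function that vanishes on $[0,\frac14]$ and equals $1$ on $[\frac12,\infty)$. For $t=(t_1,t_2,t_3,t_5)$ in a small ball $\mathcal Z\subset\mathbb C^4$, the map
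\[F_t(z)=z+\sigma(|z|)\big(t_1z^{-1}+t_2z^{-2}+t_3z^{-3}+t_5z^{-5}\big)\]
is a diffeomorphism of the plane. Its Beltrami coefficient $\lambda_t$ is supported in $\{\frac14\leq|z|\leq\frac12\}$ and depends holomorphically on $t$.

For a Beltrami coefficient $\lambda$ on $\Dk$, let $\Psi_\lambda$ be the quasiconformal self-map of $\Dk$ with that coefficient, normalized by $\Psi(0)=0$ and $\Psi_z(0)>0$. A variation $\dot\lambda$ of $\lambda$ corresponds to the Beltrami differential $\nu$ on the image with
\begin{equation}\label{e:push}
\dot\lambda=(1-|\lambda|^2)\,(\nu\circ\Psi)\,\overline{\Psi_z}/\Psi_z.
\end{equation}
Let $\nu_{t,j}$ correspond to $\p\lambda_t/\p t_j$, and set
\[G_{j\bar k}(t)=\int_\Dk\int_\Dk\frac{\nu_{t,j}(z)\,\overline{\nu_{t,k}(\zeta)}}{(1-z\bar\zeta)^4}\,d^2z\,d^2\zeta.\]
Up to a positive constant, this is the Weil-Petersson metric of the universal Teichm\"uller space along the family $\lambda_t$.

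Let $B_t=(\sqrt{kl}\,\gamma_{kl})_{k,l\geq1}$ be the Grunsky matrix of $F_t$, where near infinity
\[\log\frac{F_t(z)-F_t(\zeta)}{z-\zeta}=-\sum_{k,l}\gamma_{kl}z^{-k}\zeta^{-l}.\]
Takhtajan and Teo \cite[Chapter 2]{TT} proved that $-\log\det(1-BB^*)$ is, up to a positive constant, a K\"ahler potential for this metric. So $G$ has the extension
\[G_{j\bar k}(t,t')=c\,\frac{\p^2\mathcal K(t,t')}{\p t_j\,\p\bar t_k'},\qquad\mathcal K(t,t')=-\log\det(1-B_tB_{t'}^*),\]
which is holomorphic in $t$ and antiholomorphic in $t'$.

\begin{lemma}\label{l:calabi}
The matrix kernel $G_{j\bar k}(t,t')$ is not positive semi-definite on any ball about $0$.
\end{lemma}

\begin{proof}
Suppose that it is. Since $\mathcal K$ vanishes when $t=0$ or $t'=0$, integration along radial segments shows that $\mathcal K$ is a positive semi-definite kernel. So its matrix of Taylor coefficients is positive semi-definite. We compute the block belonging to the monomials
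\[x=t_5,\qquad y=t_1t_3,\qquad p=t_2^2,\qquad q=t_1^3.\]
These are all the monomials of weight $6$, when $t_j$ is given weight $j+1$.

The entry $B_{kl}$ has weight $k+l$. We have $\gamma_{1l}=t_l$ (with $t_4=0$) and
\[\gamma_{22}=t_3+\tfrac12t_1^2,\qquad\gamma_{24}=x+y+\tfrac12p,\qquad\gamma_{33}=x+y+p+\tfrac13q.\]
Expand $\mathcal K(t,t)=\sum_k\frac1k\tr(BB^*)^k$. The part that has weight $6$ in both $t$ and $\bar t$ is
\begin{multline*}
2|B_{15}|^2+2|B_{24}|^2+|B_{33}|^2+2|B_{11}B_{13}|^2\\
+2\re\big(B_{11}B_{22}\overline{B_{12}^2}\big)+|B_{12}^2|^2+\tfrac13|B_{11}^3|^2.
\end{multline*}
As a form in real variables $x,y,p,q$, this is
\[10x^2+16(x+y+\tfrac12p)^2+(3x+3y+3p+q)^2+6y^2+4p(2y+q)+4p^2+\tfrac13q^2.\]
At $(x,y,p,q)=(1,-1,4,-15)$ it equals $10+64+9+6-272+64+75=-44$, which is a contradiction.
\end{proof}

\subsection{Local deformations almost preserve volume.}
Let $\Fr$ be the manifold of triples $\xi=(X,p,v)$, where $v$ is a unit tangent vector at $p$. We extend $m$ to $\Fr$, uniformly in $v$. The group $\mathrm{PSL}_2(\mathbb R)$ acts along the fibers of $\Fr\to\M_g$ and preserves $m$. Each $\xi$ determines a uniformization $X=\Dk/\Gamma$ taking the standard vector at $0$ to $v$.

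Let $\nu$ be a smooth Beltrami differential with compact support in $\Dk\setminus\{0\}$. When $\inj(p)$ is large, we may transplant $\nu$ to $X$ by this uniformization. Deforming $X$ in the direction $\nu$, while keeping $p$ and the direction of $v$, defines a real vector field $V_\nu$ on that part of $\Fr$.

\begin{lemma}\label{l:div}
As $\inj(p)\to\infty$, we have $\dv V_\nu\to0$, uniformly in $g$ and for $\nu$ in compact families.
\end{lemma}

\begin{proof}
Lift a harmonic $\mu$ to a vector $H_\mu$ on $\Fr$ by keeping $p$ fixed and using $\Psi_{\eps\mu}$ as the new uniformizing coordinate. By \eqref{e:metric}, these lifts preserve the measure on the fibers. Write $V_\nu=H+Y$, where $H$ is the lift of the harmonic part of the transplant of $\nu$, and $Y$ is tangent to the fibers.

\emph{The field $Y$.} Put
\[\varsigma_\nu(z)=\frac1\pi\int_\Dk\frac{(1-|z|^2)^3\,\nu(\zeta)}{(z-\zeta)(1-\bar z\zeta)^3}\,d^2\zeta.\]
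Differentiating shows that $\nu-\pb\varsigma_\nu$ is harmonic on $\Dk$. The vector field $\varsigma_\nu$ depends equivariantly on $\nu$. In the hyperbolic metric, it and its covariant derivatives are $O(e^{-2d(0,z)})$.

Viewed as an element of $\mathfrak{sl}_2(\mathbb R)$, the vector $Y(\xi)$ is a fixed linear function of the $1$-jet at $0$ of $\sum_{\gamma\in\Gamma}\gamma^*\varsigma_\nu$. The term $\gamma=1$ is constant, and so is divergence free. Moving $\xi$ along the fiber moves the base point and replaces $\nu$ by a M\"obius image. So the other terms, together with their derivatives along the fiber, add up to $O(\sum_{\gamma\neq1}e^{-2d(0,\gamma0)})$. Hence $\dv Y\to0$.

\emph{The field $H$.} Take holomorphic normal coordinates $\tau_i$ at $X$ dual to the $\mu_i$. Regard $d\tau_i$ as a family of quadratic differentials, equal to $q_i$ at $X$. The components of $H$ are $\int_\Dk\nu\,d\tau_i$, so $\dv H$ is twice the real part of
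\[\sum_i\frac\p{\p\eps}\Big|_{0}\int_\Dk\nu\,d\tau_i,\]
where the $i$-th derivative is taken along $H_{\eps\mu_i}$.

On $X_{\eps\mu_i}$, write $d\tau_i=(q_i+\eps\dot q_i)(dz+\eps\mu_id\bar z)^2+O(\eps^2)$. Holomorphicity gives $\pb\dot q_i=\nabla_z(\mu_iq_i)$. Since the coordinates are normal, $\dot q_i$ is orthogonal to the holomorphic differentials. Now $\sum\mu_iq_i=\rho b$, and every function $f$ satisfies $\pb\nabla_z\p_zf=\frac\rho4\p_z(\Delta-2)f$. It follows that
\[\sum_i\dot q_i=-2\nabla_z\p_z(Db).\]
This tends to zero on the support of $\nu$, by Lemma~\ref{l:berg}.

It remains to account for the change of uniformizing coordinate. By the Ahlfors formula \cite{Ah},
\[\eta_i(z):=\frac{\p\Psi_{\eps\mu_i}(z)}{\p\eps}\Big|_0=\frac14\,\overline{\int_0^zq_i(\zeta)(1-\bar z\zeta)^2d\zeta}.\]
The change of coordinate contributes $-\sum_i\int\nu\,(\eta_iq_i'+2q_i\,\p_z\eta_i)$. This is a fixed linear expression in the kernel $\sum q_i(z)\overline{q_i(\zeta)}$ on a compact set, so it converges by Lemma~\ref{l:berg}.

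Thus $\dv V_\nu$ converges to a number $c(\nu)$ that depends only on $\nu$. The functional $c$ is real linear, continuous and rotation invariant, so we may replace $\nu$ by its rotational average. That average has the form $\pb(k(|z|)z\p_z)$, with $k$ compactly supported and constant near $0$. The corresponding field merely rotates $v$ at constant speed. Hence $c(\nu)=0$.
\end{proof}

For $t\in\mathcal Z$, let $\Phi_t$ be the time-one map of the time-dependent field $V_{\nu(s)}$, where $\nu(s)=\sum_jt_j\nu_{st,j}$. Put $\Fr_g=\{\xi:\inj(p)\geq R_g\}$.

\begin{lemma}\label{l:flow}
After shrinking $\mathcal Z$, the following hold uniformly for $t\in\mathcal Z$.
\begin{enumerate}
\item The map $\Phi_t$ is injective on $\Fr_g$, with Jacobian $1+o(1)$. Its image contains $\{\inj\geq CR_g\}$ and lies in $\{\inj\geq R_g/C\}$.
\item For $\xi\in\Fr_g$ and $\dot t\in\mathbb C^4$, the derivative of $t\mapsto\Phi_t(\xi)$ in the direction $\dot t$ projects to the tangent vector of $\M_g$ represented by $\sum\dot t_j\nu_{t,j}+o(|\dot t|)$, in the coordinate given by $\Phi_t(\xi)$. The error is small in sup norm and is supported in a fixed compact subset of $\Dk$.
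\end{enumerate}
\end{lemma}

\begin{proof}
The flow has bounded Teichm\"uller speed. So, forwards and backwards, it changes the pointed surface by uniformly quasiconformal maps, and changes $\inj(p)$ by bounded multiplicative and additive amounts. Part (1) then follows from Lemma~\ref{l:div}.

For (2), consider the Banach space of $C^{1,1/2}$ coefficients $\lambda$ supported in $\{\frac18\leq|z|\leq\frac34\}$. Let $\xi(\lambda)\in\Fr$ be the result of deforming $X$ by the transplant of $\lambda$. Let $\Psi^\xi_\lambda$ be the normalized self-map of $\Dk$ whose coefficient is the $\Gamma$-periodic extension of $\lambda$.

As $\inj(p)\to\infty$, that extension agrees with $\lambda$ on disks exhausting $\Dk$. So $\Psi_\lambda^\xi\to\Psi_\lambda$ in $C^{2,1/2}(|z|\leq\frac78)$, uniformly for small $\lambda$. The derivatives in $\lambda$ converge as well. Indeed, before the final rotation, both maps extend holomorphically to independent coefficients inside and outside the unit circle \cite{AB}. The extensions converge in the same way, and Cauchy's estimates apply.

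The flow line through $\xi$ is $\xi(\lambda(s))$, where $\lambda(0)=0$ and $\lambda(s)$ solves \eqref{e:push}, with $\nu=\nu(s)$ and $\Psi=\Psi^\xi_{\lambda(s)}$. With $\Psi_\lambda$ in place of $\Psi_\lambda^\xi$, the solution is $\lambda_{st}$. By smooth dependence of solutions on the equation, $\lambda(1)\to\lambda_t$ in $C^1$ as a function of $t$. One more use of \eqref{e:push} gives (2).
\end{proof}

\subsection{The contradiction.}

\begin{proof}[Proof of Theorem~\ref{t:key}]
For $\xi\in\Fr$, let $q^\xi$ be the lift of $q_u$ to $\Dk$ by the uniformization given by $\xi$. Since $m$ is invariant under $\mathrm{PSL}_2(\mathbb R)$, we have $\int|q^\xi(z)|^2dm=\rho(z)^2$ for every $z$. A kernel that is holomorphic in $z$ and antiholomorphic in $\zeta$ is determined by its diagonal, so
\begin{equation}\label{e:schur}
\int_\Fr q^\xi(z)\overline{q^\xi(\zeta)}\,dm=\frac{16}{(1-z\bar\zeta)^4}.
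\end{equation}

Let $\mathcal H_g=L^2(\Fr_g,m)$, and define $a_j:\mathcal Z\to\mathcal H_g$ by
\[a_j(t)(\xi)=\int_\Dk\nu_{t,j}\,q^{\Phi_t(\xi)}.\]
To compute inner products, we change variables using Lemma~\ref{l:flow}(1). The points of $\Fr$ missed by $\Phi_t$ have $\inj<CR_g$, and they contribute $o(1)$ by \eqref{e:escape}. So \eqref{e:schur} gives
\begin{equation}\label{e:gram}
\langle a_j(t),a_k(t)\rangle=16\,G_{j\bar k}(t)+o(1).
\end{equation}

Let $\alpha$ be the $\mathcal H_g$-valued $1$-form on $\mathcal Z$ obtained by pulling back $\p u$ under the maps $t\mapsto\Phi_t(\xi)$. By Lemma~\ref{l:flow}, $\alpha=\sum a_j\,dt_j+o(1)$. Its exterior derivative is the pullback of $\pb\p u$.

Regard $\p\pb u$ at $X$ as a kernel $\mathcal A$ on $X\times X$, so that $\iint|\mathcal A|^2=|\p\pb u|^2$. On two bounded Beltrami differentials supported in a ball $B$ of fixed radius about $p$, its value has square at most $C\iint_{B\times B}|\mathcal A|^2$. Integrating over $p$ and $X$, and using Lemma~\ref{l:flow} again, we get
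\[\|d\alpha\|_{\mathcal H_g}\leq C\|\p\pb u\|_2\to0.\]

It follows that $\pb a_j\to0$ in the Sobolev space $H^{-1}(\mathcal Z;\mathcal H_g)$. We now use the interior elliptic estimate for $\pb$, which extends to Hilbert space values by expansion in an orthonormal basis. On a smaller ball $\mathcal Z'$, it gives holomorphic maps $a_j'$ with $a_j-a_j'\to0$ in $L^2(\mathcal Z';\mathcal H_g)$.

The matrix kernels $\langle a'_j(t),a'_k(t')\rangle$ are positive semi-definite and form a normal family. By \eqref{e:gram}, a limit of them equals $16\,G_{j\bar k}$ on the diagonal, and hence everywhere. This contradicts Lemma~\ref{l:calabi}.
\end{proof}

\section{Proofs of the main results}\label{s:end}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We may assume that $K\geq1$. Finitely many genera are covered by enlarging $C_K$, so let $g$ be large. By Lemma~\ref{l:cut} and smoothing, it is enough to treat a smooth compactly supported $f$ with $|f|\leq1$.

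Let $P_\tau$ be the Markov semigroup of the Friedrichs extension of $4\Box$. By Lemma~\ref{l:cut}, it fixes the constants. The functions $u_\tau=P_\tau f$ satisfy $|u_\tau|\leq1$, and they are admissible because $\Box u_\tau=P_\tau\Box f$. Put $E(\tau)=\|\p u_\tau\|_2^2$. Then
\[\frac d{d\tau}\Var(u_\tau)=-8E(\tau),\qquad E'(\tau)=-8\|\Box u_\tau\|_2^2.\]
Let $N$ be given by Proposition~\ref{p:rough}, and let $T$ be the first time at which $E\leq g^{-2(N+K)}$. For $\tau<T$, Theorem~\ref{t:key} applies with exponent $N+K$. It gives $E'\leq-8c^2E$, where $c=c_{N+K}$ depends only on $K$. Therefore $T$ is finite, and
\[\Var(f)=8\int_0^TE\,d\tau+\Var(u_T)\leq c^{-2}\|\p f\|_2^2+2g^{-K},\]
where the last step uses Proposition~\ref{p:rough}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lip}]
After subtracting a constant, $\|f\|_\infty\leq C\sqrt g\log g$ by \cite{CP}. Now apply Theorem~\ref{t:main} with $K=2$.
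\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:exp}]
For (1), we may assume that $\Pb(N_1(A))\leq\frac34$. Then $f=(1-d(\cdot,A))_+$ has variance at least $\frac14\Pb(A)$ and energy at most $\Pb(N_1(A))-\Pb(A)$. Theorem~\ref{t:main} with exponent $K+1$ gives (1).

By iterating (1), a neighborhood of radius $O_K(\log(2/\delta))$ of a set of measure at least $\delta$ has measure greater than $\frac12$. Any two such neighborhoods meet, which gives (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:mix}]
Both $d(X,\cdot)$ and $X\mapsto\int d(X,Y)\,d\Pb(Y)$ are $1$-Lipschitz. So (1) follows from Theorem~\ref{t:lip} and the law of total variance. For (2), Theorem~\ref{t:main} gives
\[\frac d{d\tau}\Var(P_\tau f)\leq-\frac2{C_K}\Var(P_\tau f)+2g^{-K}\|f\|_\infty^2,\]
and we integrate this inequality.
\end{proof}

\end{document}
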